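\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}

\begin{document}

\title[Area theorems on symmetric spaces of higher rank]{Area theorems on symmetric spaces of higher rank and multi-parameter heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the symmetric spaces of noncompact type on which admissible convergence of harmonic functions is characterized, almost everywhere, by the finiteness of an area integral. They are exactly the products of spaces of rank one. On such a product, with any number of factors, a harmonic function satisfies one equation of heat type for each factor, and we derive the area theorem from these equations alone. The proof also covers holomorphic functions on products of Siegel upper half spaces and of a class of Siegel domains of higher rank. If one irreducible factor has rank at least two, the local Fatou theorem remains true, but no choice of differential operators, weights and regions gives an area theorem.
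\end{abstract}

\maketitle

\section{Introduction}

Calder\'on \cite{Ca1,Ca2} and Stein \cite{St61} proved that three properties of a harmonic function in a half space hold at the same boundary points, up to a null set: boundedness in a truncated cone, existence of a nontangential limit, and finiteness of the Lusin area integral. No growth condition is imposed on the function. Kor\'anyi and Putz \cite{KP1} extended this theorem to symmetric spaces of rank one.

In higher rank the approach regions have several parameters. The extension of boundary theory to this setting is part of the program described by Stein in \cite{St70}. For Poisson integrals, almost everywhere convergence was established by Knapp and Williamson \cite{KW} and Sj\"ogren \cite{Sj}. The local area theorem has been studied on products. That boundedness implies finiteness of the area integral was shown by M.-P. and P. Malliavin \cite{MM} for two half planes, and by Kor\'anyi and Putz \cite{KP2} for products of spaces of rank one. Brossard \cite{Br} proved the converse for two half planes. The global theory of multi-parameter Hardy spaces and square functions has developed much further (cf. e.g. \cite{GS,CF,Me} and, recently, \cite{FGWW,Cal,LPW}). As far as we know, the local converse has remained open for general products of spaces of rank one, and it was not known whether there is an area theorem on any irreducible space of higher rank. We answer both questions.

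Let $X=G/K$ be a Riemannian symmetric space of noncompact type, with Iwasawa decomposition $G=NAK$ and simple roots $\alpha_1,\dots,\alpha_r$. For $t\in\R_+^r$ define $\mathbf a_t\in A$ by $\alpha_j(\log\mathbf a_t)=\log t_j$, and put $\delta_tm=\mathbf a_tm\mathbf a_t^{-1}$ for $m\in N$. The map $(n,t)\mapsto n\mathbf a_tK$ identifies $X$ with its \emph{flat model} $N\times\R_+^r$, and $N$ is a subset of full measure of the Furstenberg boundary. We write $t\to0$ for $\max_jt_j\to0$. An \emph{admissible region} at $n\in N$ is a set
\begin{equation}\label{eq:region}
\{(n\delta_tm,t);\ m\in U,\ \max\nolimits_jt_j<\tau\},
\end{equation}
where $\tau>0$ and $U$ is a bounded open neighborhood of the identity. A function $u$ is \emph{admissibly bounded} at $n$ if it is bounded on one such region. It has an \emph{admissible limit} at $n$ if $u(n\delta_tm,t)$ converges to a constant as $t\to0$, uniformly for $m$ in bounded sets. A complex valued function is \emph{harmonic} if it is annihilated by all $G$-invariant differential operators without constant term.

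We allow area integrals of a very general form. A \emph{quadratic functional} is an expression
\[
\A u(n)=\Big(\sum_{i=1}^{i_0}\int_X|D_iu(x)|^2\,w_i(n,x)\,dx\Big)^{1/2},\qquad n\in N,
\]
where the $D_i$ are linear differential operators with continuous coefficients and the $w_i\geq0$ are Borel functions. We say that $X$ \emph{has an area theorem} if there is a countable family $\{\A_\nu\}$ of quadratic functionals such that, for every harmonic $u$, the sets
\[
\{n;\ u\text{ has an admissible limit at }n\},\qquad\{n;\ \A_\nu u(n)<\infty\text{ for some }\nu\}
\]
differ by a null set. The index $\nu$ accounts for apertures and truncations.

\begin{thm}\label{thm:main}
A Riemannian symmetric space of noncompact type has an area theorem if and only if all its irreducible factors have rank one.
\end{thm}

The positive half extends to holomorphic functions through an idea of Wang and Wu \cite{WW}, who had first observed it with Chang, Duong and Li in the quaternionic case. On the flat model of a product of Siegel upper half spaces, a holomorphic function satisfies one heat equation for each factor, and these equations can be used one after another. In \cite{WW} this gives a global reproducing formula. We use the equations locally, and in a form which includes harmonic functions.

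Let $N$ be a stratified group with dilations $\delta_t$ and homogeneous dimension $Q$. Let $X_i$ be a basis of left invariant vector fields, homogeneous of degrees $d_i$. On $N\times\R_+$ put
\[
Y_i=t^{d_i}X_i,\qquad H=t\partial_t,\qquad \nabla=\big(\kappa H,(Y_i)_{i\in I}\big),
\]
where $\kappa\geq0$ and $I$ contains all $i$ with $d_i=1$. For $c>0$ consider the equation
\begin{equation}\label{eq:heat}
c\,Hu=\nabla\cdot\nabla u=\kappa^2H^2u+\sum_{i\in I}Y_i^2u .
\end{equation}
If $\kappa=0$ and $I$ is the first layer, this is the heat equation of a sub-Laplacian, with time a multiple of $t^2$. The Laplace--Beltrami equation in rank one is the case $\kappa=1$, $c=Q$, with all indices in $I$.

Now take $k$ such factors, with their own $N_j,Q_j,\kappa_j,c_j,\nabla_j$, and put $N=N_1\times\dots\times N_k$. A \emph{solution} is a smooth function on $N\times\R_+^k$ which satisfies \eqref{eq:heat} in each factor. Admissible regions are again given by \eqref{eq:region}. Let $|\cdot|$ be the Carnot--Carath\'eodory norm of a factor. For $J\subset\{1,\dots,k\}$ put $\nabla_J=\bigotimes_{j\in J}\nabla_j$ and
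\begin{align*}
\Gamma_{a,\tau}(n)&=\{(n',t);\ |n_j^{-1}n_j'|<at_j,\ t_j<\tau\text{ for all }j\},\\
\Gamma^J_{a,\tau}(n)&=\{(n',t)\in\Gamma_{a,\tau}(n);\ t_j>\tau/2\text{ for }j\notin J\}.
\end{align*}
The \emph{area integral} is defined by
\begin{equation}\label{eq:area}
\A_{a,\tau}u(n)^2=\sum_{J\neq\emptyset}\int_{\Gamma^J_{a,\tau}(n)}|\nabla_Ju|^2\,dV,\qquad dV=\prod_{j=1}^k\frac{dn'_j\,dt_j}{t_j^{Q_j+1}} .
\end{equation}
The terms with $J\ne\{1,\dots,k\}$ are needed because $u$ may be independent of some factors.

\begin{thm}\label{thm:product}
Let $k\geq1$ and let $u$ be a solution on $N\times\R_+^k$. For almost every $n\in N$ the following are equivalent:
\begin{enumerate}
\item[(i)] $u$ is admissibly bounded at $n$;
\item[(ii)] $u$ has an admissible limit at $n$;
\item[(iii)] $\A_{a,\tau}u(n)<\infty$ for some rational $a,\tau>0$.
\end{enumerate}
\end{thm}

The main point is that (iii) implies (ii). The equations express $u$ as an iterated vertical integral of a divergence in each variable. We cut off the field inside these divergences. This keeps the cancellation in all parameters and does not change $u$ on the cones under consideration, so an $L^2$ estimate finishes the proof. Cutting off inside a reproducing formula is familiar from the atomic decomposition of Chang and Fefferman \cite{CF}. The formula used here is local and needs no growth condition. To pass from (i) to (iii) we adapt the method of Merryfield \cite{Me}.

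With $\kappa=0$, the theorem applies to holomorphic functions on Siegel domains of higher rank. Let
\[
\mathcal U=\{(w,z)\in\C^p\times\C^q;\ \operatorname{Im}w-\Phi(z,z)\in\Omega\},
\]
where $\Omega\subset\R^p$ is an open convex cone containing no line, and $\Phi$ is a Hermitian map with $\Phi(z,z)\in\overline\Omega\setminus\{0\}$ for $z\neq0$. We call $\mathcal U$ \emph{Levi generated} if every point of $\Omega$ is a finite sum of values $\Phi(z,z)$. Siegel upper half spaces have this property. So does the domain defined by $\Phi(z,z)=zz^*$, where $z$ is a rectangular matrix and $\Omega$ is the cone of positive definite Hermitian matrices; its rank is arbitrary. The flat model of $\mathcal U$ is $N\times\Omega$, where $N$ is the Shilov boundary and $y=\operatorname{Im}w-\Phi(z,z)$ is the second coordinate. Put $\mathbf e=\sum_i\Phi(f_i,f_i)$, where $f_i$ is the standard basis of $\C^q$.

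\begin{cor}\label{cor:siegel}
Let $F$ be holomorphic on a product of $k$ Levi generated Siegel domains. Put $u(n,t)=F(n,t_1^2\mathbf e_1,\dots,t_k^2\mathbf e_k)$, and form \eqref{eq:area} with the horizontal gradients $\nabla_j$. For almost every point $n$ of the Shilov boundary, $\A_{a,\tau}u(n)$ is finite for some rational $a,\tau>0$ if and only if
\[
F(n\delta_tm,t_1^2y_1,\dots,t_k^2y_k)
\]
converges to a constant as $t\to0$, uniformly for $m$ and $y_j$ in compact subsets of $N$ and $\Omega_j$.
\end{cor}

For harmonic functions on an irreducible space of higher rank the situation is different. Near a wall of the Weyl chamber there are lacunary series which converge admissibly as soon as their coefficients are bounded. A quadratic functional cannot detect such a condition.

\begin{thm}\label{thm:negative}
Suppose that $X$ has an irreducible factor of rank at least two, and let $\{\A_\nu\}$ be a countable family of quadratic functionals. Then at least one of the following holds.
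\begin{enumerate}
\item[(1)] Some harmonic $u$ has admissible limit $0$ at every point of $N$, while $\A_\nu u=\infty$ for all $\nu$ on a set of positive measure.
\item[(2)] Some harmonic $v$ is admissibly bounded at no point of $N$, while $\A_\nu v<\infty$ for some $\nu$ on a set of positive measure.
\end{enumerate}
\end{thm}

Only the area integral is responsible for this failure. The following local Fatou theorem is proved by the barrier method of \cite{Ca1}. We include it because we have not found it stated for irreducible spaces of higher rank.

\begin{prop}\label{prop:fatou}
Let $X$ be any Riemannian symmetric space of noncompact type. A solution of the Laplace--Beltrami equation on $X$ has an admissible limit at almost every point at which it is admissibly bounded.
\end{prop}

In Section 2 we describe the flat model and collect estimates for solutions and for averaging operators. Section 3 shows that boundedness gives a finite area integral. The converse is proved in Section 4, together with Theorem \ref{thm:product} and Corollary \ref{cor:siegel}. Section 5 contains the lacunary construction and the proofs of Theorems \ref{thm:negative} and \ref{thm:main}. Proposition \ref{prop:fatou} is proved in Section 6.

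\section{The flat model}

\subsection{The group $S$ and the heat equations}
Consider one factor. The set $S=N\times\R_+$ is a group under $(n,t)(m,s)=(n\delta_tm,ts)$. The fields $H,Y_i$ are left invariant, and $[H,Y_i]=d_iY_i$. They are skew-adjoint with respect to
\[
d\mu=dn\,dt/t,
\]
and $dV=t^{-Q}d\mu$ is a left Haar measure. A \emph{word} is a product of these fields. We use the same letters $S$, $\mu$ for the product of $k$ factors, and put
\[
B(n,t)=\{n';\ |n_j^{-1}n_j'|<t_j\text{ for all }j\},\qquad t^Q=\prod_jt_j^{Q_j}.
\]
If $a<b$, the triangle inequality gives a neighborhood $O$ of the identity of $S$ such that
\begin{equation}\label{eq:nbhd}
\Gamma_{a,\infty}(n)\,O\subset\Gamma_{b,\infty}(n)\qquad\text{for all }n .
\end{equation}
If $O$ is small, right multiplication by its elements changes each $t_j$ by a factor close to $1$.

For a symmetric space of rank one, $N$ is stratified by $\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha}$. After normalizing the metric, we can choose the $X_i$ so that $H,Y_i$ is an orthonormal frame. The Laplace--Beltrami operator is then $H^2-QH+\sum_iY_i^2$, and it generates the algebra of invariant differential operators (cf. \cite{He}). Hence the harmonic functions on a product of spaces of rank one are exactly the solutions in our sense.

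For a Siegel domain, $N=\R^p\times\C^q$ acts by the holomorphic automorphisms
\[
(s,v)\cdot(w,z)=\big(w+s+2\mathbf i\Phi(z,v)+\mathbf i\Phi(v,v),\ z+v\big).
\]
The dilations are $\delta_t(s,v)=(t^2s,tv)$, and the point $(n,y)$ of the flat model is $n\cdot(\mathbf iy,0)$. Let $X_f$ be the left invariant field generated by $(0,f)$. The next statement is proved in \cite{WW} for Siegel upper half spaces.

\begin{prop}\label{prop:holo}
If $\mathcal U$ is Levi generated, then $N$ is stratified and $\mathbf e\in\Omega$. If $F$ is holomorphic on $\mathcal U$, then $u(n,t)=F(n,t^2\mathbf e)$ satisfies \eqref{eq:heat} with $\kappa=0$, $c=2$ and $\nabla=(tX_{f_i},tX_{\mathbf if_i})_i$.
\end{prop}

\begin{proof}
The bracket $[X_f,X_{\mathbf if}]$ is a fixed nonzero multiple of the central field $\Phi(f,f)$, and these vectors span $\R^p$. So $N$ is stratified. If a nonzero linear form $\xi$ is nonnegative on $\Omega$, then $\xi\circ\Phi$ is positive semidefinite and nonzero. Its trace $\xi(\mathbf e)$ is therefore positive, and $\mathbf e\in\Omega$.

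By left invariance it suffices to check the equation at the identity of $N$. For $\zeta\in\C$, the point $((0,\zeta f),y)$ is $(\mathbf iy+\mathbf i|\zeta|^2\Phi(f,f),\zeta f)$. Take the Laplacian of $F$ in $\zeta$ at $0$. Since $F$ is holomorphic, we find that $(X_f^2+X_{\mathbf if}^2)F$ is $4$ times the derivative of $F$ in $y$ in the direction $\Phi(f,f)$. Summing over $f=f_i$ and multiplying by $t^2$ gives $\nabla\cdot\nabla u=2Hu$.
\end{proof}

\subsection{Interior estimates}

\begin{lem}\label{lem:interior}
Let $O$ be a neighborhood of the identity of $S$, let $D$ be a left invariant differential operator on $S$, and let $J\subset\{1,\dots,k\}$. Then every solution satisfies
\[
|D\nabla_Ju(x)|^2\leq C\int_{xO}|\nabla_Ju|^2\,dV,\qquad x\in S,
\]
with $C$ independent of $u$ and $x$.
\end{lem}

\begin{proof}
By left invariance we take $x$ to be the identity. Let first $k=1$, and let $O$ be a small coordinate ball. The components of $\nabla$ and $H$ generate the Lie algebra of $S$, so \eqref{eq:heat} is hypoelliptic by H\"ormander's theorem \cite{Ho}. The solutions in $L^2(O)$ thus form a Hilbert space contained in $C^\infty(O)$. The closed graph theorem gives the case $J=\emptyset$.

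For $J=\{1\}$, consider the solutions on $O$ with $\nabla u\in L^2(O)$, modulo constants. Each $Y_iu$ is obtained by applying differential operators to $\nabla u$, because $N$ is stratified. The same holds for $Hu$ by \eqref{eq:heat}. So $\|\nabla u\|_{L^2(O)}$ is a norm. For a Cauchy sequence $u_l$, the differentials $du_l$ converge as distributions. After subtracting constants, $u_l$ converges as distributions to a solution. Hence the space is complete, and its inclusion in $C^\infty(O)/\C$ is continuous by the closed graph theorem. This is the required estimate.

For general $k$, apply these two cases in one factor after another. This is possible because derivatives in one factor commute with the equations in the others.
\end{proof}

\subsection{Averaging operators}
On one factor, define for $\psi\in C_c^\infty(N)$
\[
P^\psi g(n,t)=P^\psi_tg(n)=\int_Ng(n\delta_tm)\psi(m)\,dm .
\]
Fix $\phi\in C_c^\infty(N)$ with $\phi\geq0$, $\int\phi=1$ and $\phi(m^{-1})=\phi(m)$. We write $P=P^\phi$.

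\begin{lem}\label{lem:average}
\begin{enumerate}
\item[(a)] If $D$ is a nonempty word, then $DP^\psi=P^{\psi_D}$, where $\int\psi_D=0$ and $\operatorname{supp}\psi_D\subset\operatorname{supp}\psi$.
\item[(b)] $HP=\sum_{d_i=1}Y_iP^{\psi_i}$, where $\int\psi_i=0$ and $\operatorname{supp}\psi_i\subset\operatorname{supp}\phi$.
\item[(c)] If $\int\psi=0$, then $\|P^\psi g\|_{L^2(S,\mu)}\leq C\|g\|_{2}$.
\item[(d)] For $g\in C_c^\infty(N)$,
\[
\Big\|P_t^\psi g-g\int\psi\Big\|_2\leq C\sum_it^{d_i}\|X_ig\|_2,\qquad\|P^\psi_tX_ig\|_2\leq Ct^{-d_i}\|g\|_2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\widetilde X_i$ be the right invariant field corresponding to $X_i$. Write the generator of the dilations as $\sum_ip_i\widetilde X_i$, with polynomials $p_i$. The fields $\widetilde X_i$ are divergence free, and a change of variables gives
\[
Y_iP^\psi=-P^{\widetilde X_i\psi},\qquad HP^\psi=\sum_iY_iP^{p_i\psi}.
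\]
This proves (a). If $d_i=1$, then $p_i$ is an exponential coordinate, hence odd, and $\int p_i\phi=0$. If $d_i>1$, then $Y_i$ is a linear combination of words $Y_{i'}D$ with $d_{i'}=1$ and $D$ nonempty. So (b) follows from (a).

Part (c) is the $L^2$ Littlewood--Paley inequality on $N$ \cite[Chapter 7]{FS}. For the first estimate in (d), integrate the derivative of $g$ along the one-parameter subgroup through $\delta_tm$ and use Minkowski's inequality. The second follows from $P_t^\psi X_ig=-t^{-d_i}P_t^{X_i\psi}g$.
\end{proof}

On a product, $P$ denotes the composition of the operators $P$ of the factors. Let $M_j$ be the Hardy--Littlewood maximal operator of $N_j$. Since $M_1\cdots M_k$ is bounded on $L^2(N)$, the strong density theorem holds: almost every point $n$ of a measurable set $E$ is a \emph{point of density}, that is,
\[
|B(n,t)\setminus E|/|B(n,t)|\to0\qquad\text{as }t\to0 .
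\]
At such a point, $P\mathbf 1_E$ has admissible limit $1$.

\section{The finiteness of the area integral}

The following is a version of Merryfield's lemma \cite{Me} for the equation \eqref{eq:heat}. Both sides are quadratic in $g$, which allows us to iterate it.

\begin{lem}\label{lem:energy}
On one factor, there are finitely many $\psi_l\in C_c^\infty(N)$, with integral zero and support in $\operatorname{supp}\phi$, with the following property. Let $u$ be a solution, let $g\in L^2(N)$ be real with compact support, and let $\theta\in C_c^\infty(\R_+)$, $0\leq\theta\leq1$. Put $\eta=|H\theta|+|H\theta|^2$. Then
\[
\int_S|\nabla u|^2\theta^2(Pg)^2d\mu\leq C\int_S|u|^2\Big(\theta^2\sum_l(P^{\psi_l}g)^2+\eta\,(Pg)^2\Big)d\mu,
\]
with $C$ independent of $u,g,\theta$.
\end{lem}

\begin{proof}
Put $v=Pg$ and $\omega=\theta v\in C_c^\infty(S)$. By \eqref{eq:heat},
\[
\nabla\cdot\nabla|u|^2-cH|u|^2=2|\nabla u|^2 .
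\]
Multiplying by $\omega^2$ and integrating by parts, we get
\[
\int|\nabla u|^2\omega^2d\mu=-\int\omega\,\nabla\omega\cdot\nabla|u|^2d\mu+c\int|u|^2\omega H\omega\,d\mu .
\]
By Lemma \ref{lem:average}(b), $\omega H\omega=\theta(H\theta)v^2+\theta^2v\sum_{d_i=1}Y_iv_i$ with $v_i=P^{\psi_i}g$. Moreover,
\[
\int|u|^2\theta^2v\,Y_iv_i\,d\mu=-\int\theta^2v_i\big(vY_i|u|^2+|u|^2Y_iv\big)d\mu .
\]
These $Y_i$ are components of $\nabla$. We have $\big|\nabla|u|^2\big|\leq2|u||\nabla u|$ and $|\nabla\omega|\leq\theta|\nabla v|+\kappa|H\theta||v|$. The Cauchy--Schwarz inequality now lets us absorb all terms containing $\nabla u$ into the left side. What remains is bounded by
\[
C\int|u|^2\Big(\theta^2|\nabla v|^2+\theta^2\sum v_i^2+\eta v^2\Big)d\mu .
\]
By Lemma \ref{lem:average}(a), the components of $\nabla v$ have the required form.
\end{proof}

\begin{prop}\label{prop:finite}
Let $u$ be a solution, and suppose that $|u|\leq1$ on $\Gamma_{a,\tau}(n)$ for all $n$ in a compact set $E$. Then for almost every $n\in E$ and every positive integer $b$, there is a rational $\sigma>0$ with $\A_{b,\sigma}u(n)<\infty$.
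\end{prop}

\begin{proof}
In each factor choose $\phi$ supported in $\{|m|<a\}$. Put $g=\mathbf 1_E$, and fix a rational $\sigma<\tau/2$ and a nonempty set $J$. For small $\varepsilon>0$, choose $\theta$ equal to $1$ on $[\varepsilon,\sigma]$ and supported in $(\varepsilon/2,2\sigma)$, with $|H\theta|\leq C$. Then $\int\eta\,dt/t\leq C$.

For $j\in J$, let $\Theta_j$ be any of the operators $\theta P^{\psi_l}$ and $\eta^{1/2}P$ of the $j$-th factor. For $j\notin J$, let $\Theta_j=\mathbf 1_{(\sigma/2,\sigma)}(t_j)P$. By Lemma \ref{lem:average}(c), all these operators map $L^2(N_j)$ to $L^2(S_j,\mu)$ with norms bounded independently of $\varepsilon$.

Apply Lemma \ref{lem:energy} successively for $j\in J$, with the other variables frozen. At each step $u$ is replaced by its derivatives in the factors not yet treated, and $g$ by its averages in the other factors. We obtain
\[
\int_S|\nabla_Ju|^2(Pg)^2\prod_{j\in J}\theta(t_j)^2\prod_{j\notin J}\mathbf 1_{(\sigma/2,\sigma)}(t_j)\,d\mu
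\leq C\sum\int_S|u|^2\,|\Theta_1\cdots\Theta_kg|^2d\mu,
\]
where the sum runs over the finitely many choices of the $\Theta_j$. If $\Theta_1\cdots\Theta_kg(x)\neq0$, then $x\in\Gamma_{a,\tau}(n)$ for some $n\in E$, so $|u(x)|\leq1$. The right side is therefore at most $C|E|$. Letting $\varepsilon\to0$ gives
\begin{equation}\label{eq:energy}
\int_{\{t_j<\sigma\text{ for all }j,\ t_j>\sigma/2\text{ for }j\notin J\}}|\nabla_Ju|^2(Pg)^2\,d\mu<\infty .
\end{equation}

Let $E_{b,\sigma}$ be the closed set of $n\in E$ such that $Pg\geq1/2$ on $\Gamma_{b,\sigma}(n)$. A point $(n',t)$ lies in $\Gamma_{b,\sigma}(n)$ only for $n$ in a set of measure at most $C_bt^Q$. By Fubini's theorem and \eqref{eq:energy}, $\int_{E_{b,\sigma}}(\A_{b,\sigma}u)^2dn<\infty$. Every point of density of $E$ belongs to $E_{b,\sigma}$ for small $\sigma$, and there are only countably many pairs $(b,\sigma)$.
\end{proof}

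\section{The existence of admissible limits}

\subsection{Estimates for vertical integral operators}
On one factor, let $\|w\|_{(\ell)}^2$ be the sum of $\|Dw\|^2_{L^2(\mu)}$ over all words $D$ of length at most $\ell$, including the empty word. On a product, we sum over all $D=D_1\cdots D_k$, where $D_j$ is a word of length at most $\ell$ in the $j$-th factor.

We need three kinds of operators on one factor:
\begin{equation}\label{eq:T}
Tw(n,t)=\int_t^\infty Y_iw(n,s)\frac{ds}s,\qquad Tw=w,\qquad Tw(n,t)=\int_t^\infty\zeta(s)w(n,s)\frac{ds}s,
\end{equation}
where $\zeta\in C_c^\infty(\R_+)$. As in Cotlar's inequality, each is an average plus a square integrable remainder.

\begin{lem}\label{lem:split}
Let $T$ be one of the operators \eqref{eq:T}, and let $\ell\geq0$, $\tau>0$. There are linear operators $T^0$ and $R$ such that, for $w\in C_c^\infty(S)$, we have $Tw=P(T^0w)+Rw$ and
\[
\|T^0w\|_{L^2(N)}+\|DRw\|_{L^2(\{t<2\tau\},\mu)}\leq C\|w\|_{(\ell+2)}
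\]
for every word $D$ of length at most $\ell$.
\end{lem}

\begin{proof}
For the second kind take $T^0=0$. For the other two, let $G$ be $Y_iw$ or $\zeta w$, respectively. Write $G_s=G(\cdot,s)$ and define $T^0w=\int_0^\infty G_s\,ds/s$. Let $\gamma(s)^2$ be the sum of $\|Dw(\cdot,s)\|_2^2$ over all words of length at most $\ell+2$, so that $\int\gamma^2ds/s=\|w\|_{(\ell+2)}^2$. We use repeatedly that the kernel $\min(s/t,t/s)$ defines a bounded operator on $L^2(ds/s)$.

For $s<t$ we have
\[
|\langle G_s,G_t\rangle|\leq C(s/t)\gamma(s)\gamma(t).
\]
For the first kind this follows from $\langle G_s,G_t\rangle=-(s/t)^{d_i}\langle w(\cdot,s),Y_i^2w(\cdot,t)\rangle$. For the third kind, $s$ and $t$ stay in a compact subset of $\R_+$. The bound for $T^0$ follows.

The remainder is
\[
Rw(\cdot,t)=\int_t^\infty(G_s-P_tG_s)\frac{ds}s-\int_0^tP_tG_s\frac{ds}s .
\]
Let $D$ be a word in the fields $Y$ only, and let it act at height $t$.

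Suppose $s>t$. If $D$ is empty, Lemma \ref{lem:average}(d) gives $\|G_s-P_tG_s\|_2\leq C(t/s)\gamma(s)$. If $D$ is nonempty, then $\|DG_s\|_2\leq C(t/s)\gamma(s)$ by homogeneity. The function $DP_tG_s=P_t^{\phi_D}G_s$ obeys the same bound by Lemma \ref{lem:average}(a),(d).

Suppose $s<t<2\tau$. Then $\|DP_tG_s\|_2\leq C(s/t)\gamma(s)$. For the first kind this is the second estimate of Lemma \ref{lem:average}(d). For the third kind, $G_s=0$ unless $s$ is bounded below, and then so is $s/t$. Together these estimates give the bound for $DRw$.

By $[H,Y_i]=d_iY_i$, any other word is a linear combination of words in the $Y$'s and of words $D'H$, all of length at most $\ell$. Since
\[
HRw=-G-P^{\phi_H}(T^0w),
\]
the terms $D'HRw$ are bounded by Lemma \ref{lem:average}(a),(c) and the estimate for $T^0$.
\end{proof}

\begin{prop}\label{prop:maximal}
Let $T=T_1\cdots T_k$, where $T_j$ is an operator \eqref{eq:T} in the $j$-th factor, and let $a,\tau>0$. Let $w\in C^\infty(S)$ be supported in $K_0\times(0,\tau]^k$ with $K_0$ compact, and suppose that $\|w\|_{(\ell)}<\infty$ for all $\ell$. Then for almost every $n$, the function $Tw$ is bounded on $\Gamma_{a,\tau}(n)$ and has a limit in this region as $t\to0$.
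\end{prop}

\begin{proof}
Put $v^*(n)=\sup_{\Gamma_{a,\tau}(n)}|v|$ and fix $\ell>\frac12\max_j\dim S_j$. We claim that
\begin{equation}\label{eq:maximal}
\|(Tw)^*\|_{L^2(N)}\leq C\|w\|_{(\ell+2)} .
\end{equation}
Suppose first that $w\in C_c^\infty(S)$. By Lemma \ref{lem:split},
\[
Tw=\sum_J\Big(\prod_{j\in J}P_j\Big)F_J,\qquad F_J=\prod_{j\in J}T_j^0\prod_{j\notin J}R_j\,w .
\]
Here $F_J$ is a function of $n_j$ for $j\in J$ and of $(n_j,t_j)$ for $j\notin J$. Let $D$ be a product of words of length at most $\ell$, one in each factor $j\notin J$. Applying Lemma \ref{lem:split} in one variable after another, we see that the $L^2$ norm of $DF_J$ on $\{t_j<2\tau,\ j\notin J\}$ is at most $C\|w\|_{(\ell+2)}$.

Let $F_J^\sharp(n)$ be the supremum of $|F_J|$ over the cones of aperture $a$ and height $\tau$ in the factors $j\notin J$. Apply the Sobolev inequality on left translates of a small neighborhood of the identity in these factors. By \eqref{eq:nbhd}, $F_J^\sharp(n)^2$ is at most a constant times the integral of $\sum_D|DF_J|^2$, with respect to $dV$, over the corresponding cones of aperture $2a$ and height $2\tau$. Integration in $n$ turns $dV$ into a multiple of $d\mu$. Hence $\|F_J^\sharp\|_2\leq C\|w\|_{(\ell+2)}$. Since
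\[
\Big(\prod_{j\in J}P_j\,F_J\Big)^*\leq C\prod_{j\in J}M_j\,F_J^\sharp,
\]
we obtain \eqref{eq:maximal}.

For general $w$, let $w_\varepsilon=w\prod_j\vartheta(t_j/\varepsilon)$, where $\vartheta$ is smooth, equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$. Then $w_\varepsilon\in C_c^\infty(S)$, and $\|w-w_\varepsilon\|_{(\ell+2)}\to0$ by dominated convergence. Also $Tw_\varepsilon=Tw$ where all $t_j>2\varepsilon$. So \eqref{eq:maximal} holds for $w$ by Fatou's lemma, and likewise for $w-w_\varepsilon$. This gives the boundedness.

Where all $t_j<\varepsilon$, the function $Tw_\varepsilon$ is a continuous function of $n$ alone. The oscillation of $Tw$ in $\Gamma_{a,\tau}(n)$ as $t\to0$ is therefore at most $2(T(w-w_\varepsilon))^*(n)$. This tends to $0$ in $L^2$ as $\varepsilon\to0$.
\end{proof}

\subsection{A local reproducing formula}

\begin{prop}\label{prop:limit}
Let $u$ be a solution. For almost every $n$ with $\A_{a,\tau}u(n)<\infty$, the function $u$ is bounded on $\Gamma_{a/8,\tau/2}(n)$ and has a limit in this region as $t\to0$.
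\end{prop}

\begin{proof}
By inner regularity it suffices to treat a compact set $E$ on which $\A_{a,\tau}u$ is bounded. For $\delta>0$ let
\[
E_\delta=\{n\in E;\ |E\cap B(n,at/2)|\geq\delta t^Q\text{ for all }t\in(0,\tau)^k\}.
\]
This set is compact. Every point of density of $E$ belongs to some $E_\delta$: the inequality holds when all $t_j$ are less than some $\tau'$, and we may shrink the larger coordinates at the cost of a constant. So we fix $\delta$ and work on $E_\delta$. Put
\[
\mathcal R_b=\bigcup_{n\in E_\delta}\Gamma_{b,\infty}(n),\qquad\mathcal R^J=\bigcup_{n\in E_\delta}\Gamma^J_{a/2,\tau}(n).
\]
If $(n',t)\in\Gamma^J_{a/2,\tau}(n)$, then $(n',t)\in\Gamma^J_{a,\tau}(n'')$ for all $n''\in B(n,at/2)$. Hence, for $J\neq\emptyset$,
\begin{equation}\label{eq:sawtooth}
\delta\int_{\mathcal R^J}|\nabla_Ju|^2d\mu\leq\int_E(\A_{a,\tau}u)^2dn<\infty .
\end{equation}

Choose a smooth $\theta$ equal to $1$ on $(0,0.6\tau]$ and to $0$ on $[0.9\tau,\infty)$. Choose $\widetilde\theta\in C_c^\infty((0.55\tau,0.95\tau))$ equal to $1$ on $[0.6\tau,0.9\tau]$. In one factor, equation \eqref{eq:heat} gives
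\[
cH(\theta u)=\nabla\cdot(\theta\nabla u)+(H\theta)(cu-\kappa^2Hu).
\]
Integrating from $t$ to $\infty$ with respect to $ds/s$, we get
\begin{equation}\label{eq:reproduce}
c\,\theta u=-\sum_{i\in I}\int_t^\infty Y_i(\theta Y_iu)\frac{ds}s+\kappa\,\theta\,(\kappa Hu)-\int_t^\infty(H\theta)\,\widetilde\theta\,(cu-\kappa^2Hu)\frac{ds}s .
\end{equation}
The three terms involve the three kinds of operators \eqref{eq:T}. Apply \eqref{eq:reproduce} in each factor. We find that $u\prod_j\theta(t_j)$ is a finite linear combination of functions $T_1\cdots T_kw$, where
\begin{equation}\label{eq:w}
w=\prod_{j\in J}\theta(t_j)\prod_{j\notin J}\widetilde\theta(t_j)\,Dv .
\end{equation}
Here $J\subset\{1,\dots,k\}$, $v$ is a component of $\nabla_Ju$, and $D$ is a left invariant differential operator in the factors outside $J$.

Next we cut off $w$. Let
\[
\chi(x)=\int_S\mathbf 1_{\mathcal R_{a/6}}(xy)\varphi(y)\,dV(y),
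\]
where $\varphi\in C_c^\infty(S)$ has integral one and is supported close to the identity. By \eqref{eq:nbhd}, $\chi=1$ on the open set $\mathcal R_{a/8}$ and $\operatorname{supp}\chi\subset\mathcal R_{a/4}$. All left invariant derivatives of $\chi$ are bounded, since they can be moved onto $\varphi$.

The value $T_1\cdots T_kw(n,t)$ depends only on the restriction of $w$ to an arbitrarily small neighborhood of $\{(n,s);\ s_j\geq t_j\text{ for all }j\}$. This set lies in $\mathcal R_{a/8}$ whenever $(n,t)$ does. Therefore
\begin{equation}\label{eq:local}
T_1\cdots T_kw=T_1\cdots T_k(\chi w)\qquad\text{on }\mathcal R_{a/8}.
\end{equation}

We check that $\chi w$ satisfies the hypotheses of Proposition \ref{prop:maximal}. The support condition is clear. If $J=\emptyset$, then $\chi w\in C_c^\infty(S)$. If $J\neq\emptyset$, there is a small neighborhood $O$ of the identity such that $xO\subset\mathcal R^J$ for all $x\in\operatorname{supp}(\chi w)$. By \eqref{eq:w} and Lemma \ref{lem:interior}, every left invariant derivative $D'$ satisfies
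\[
|D'(\chi w)(x)|^2\leq C\int_{xO}|\nabla_Ju|^2dV,\qquad x\in\operatorname{supp}(\chi w).
\]
Integrate with respect to $d\mu(x)$. By Fubini's theorem and \eqref{eq:sawtooth},
\[
\|\chi w\|_{(\ell)}^2\leq C_\ell\int_{\mathcal R^J}|\nabla_Ju|^2d\mu<\infty .
\]
Since $\prod_j\theta(t_j)=1$ on $\Gamma_{a/8,\tau/2}(n)$, the result follows from \eqref{eq:local} and Proposition \ref{prop:maximal}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:product} and Corollary \ref{cor:siegel}}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Clearly (ii) implies (i). By Proposition \ref{prop:limit}, (iii) implies (i) almost everywhere. The set where (i) holds is a countable union of compact sets to which Proposition \ref{prop:finite} applies, after dividing $u$ by a constant. So at almost every point of this set, for each positive integer $b$ there is a rational $\sigma$ with $\A_{b,\sigma}u(n)<\infty$. This gives (iii). By Proposition \ref{prop:limit} it also gives, almost everywhere, a limit within aperture $b/8$ for every $b$. These limits agree, so (ii) holds.
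\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:siegel}]
By Proposition \ref{prop:holo}, $u$ is a solution. In view of Theorem \ref{thm:product}, we only have to show that an admissible limit $L$ of $u$ at $n$ gives the stated convergence of $F$. We use analytic discs attached to quadrics, as in \cite{BP}.

Consider one factor, and let $y$ vary in a compact subset of $\Omega$. Fix $\varepsilon>0$ such that $y-\varepsilon\mathbf e\in\Omega$ for all these $y$. By Carath\'eodory's theorem, $y-\varepsilon\mathbf e=\sum_{l=1}^p\Phi(v_l,v_l)$. The $v_l$ are uniformly bounded, because $\xi\circ\Phi$ is positive definite when $\xi$ is interior to the dual cone. Put
\[
z(\zeta)=\sum_lv_l\zeta^l,\qquad w(\zeta)=\mathbf iy+2\mathbf i\sum_{l>l'}\Phi(v_l,v_{l'})\zeta^{l-l'},\qquad|\zeta|\leq1 .
\]
For $|\zeta|=1$ we have $\operatorname{Im}w-\Phi(z,z)=\varepsilon\mathbf e$. The disc lies in $\mathcal U$ by convexity, and its center is $(\mathbf iy,0)$.

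Take the product of such discs, with a common $\varepsilon$, and move it by $\delta_t$ and $n\delta_tm$. The maximum principle gives
\[
|F(n\delta_tm,t_1^2y_1,\dots,t_k^2y_k)-L|\leq\sup_{m'\in U}|u(n\delta_tm',\sqrt\varepsilon\,t)-L|
\]
for a fixed bounded set $U$. The right side tends to $0$.
\end{proof}

\section{Spaces with an irreducible factor of higher rank}

\subsection{Lacunary harmonic functions}
We use standard structure theory (cf. \cite{He}). Let $2\rho$ be the sum of the positive roots with multiplicities $m_\alpha$. For a linear form $\beta=\sum\beta_i\alpha_i$, write $t^\beta=\prod t_i^{\beta_i}$. The function $t^{2\rho}$ is a Poisson kernel of $X$, so it is harmonic.

Suppose that $X$ has an irreducible factor of rank at least two. Number the simple roots so that $\alpha=\alpha_1$ is not orthogonal to $\alpha_2$. Let $G_\alpha$ be the subgroup of rank one generated by the root spaces of $\pm\alpha$. Its symmetric space $X_\alpha=N_\alpha\times\R_+$ has homogeneous dimension $Q=m_\alpha+2m_{2\alpha}$. Put
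\[
\beta=2\rho-Q\alpha .
\]
This is the sum, with multiplicities, of the positive roots which are not multiples of $\alpha$. It is invariant under the reflection in $\alpha$, hence orthogonal to $\alpha$. Clearly $\beta_i>0$ for $i\geq2$. Since $\alpha_1+\alpha_2$ is a root, we also have
\begin{equation}\label{eq:beta}
\beta_1>0 .
\end{equation}
This is the only use of the hypothesis on the rank.

Write $N=N'N_\alpha$, where the normal subgroup $N'$ corresponds to the roots in the sum $\beta$. Let $n_\alpha$ be the component of $n$ in $N_\alpha$.

\begin{lem}\label{lem:lift}
If $h$ is a bounded harmonic function on $X_\alpha$, then $t^\beta h(n_\alpha,t_1)$ is harmonic on $X$.
\end{lem}

\begin{proof}
Let $A'=\exp(\ker\alpha)$. Every point of $X$ is uniquely of the form $n'\mathbf a'x_\alpha$ with $n'\in N'$, $\mathbf a'\in A'$ and $x_\alpha\in X_\alpha$. For the point $(n,t)$ we have $x_\alpha=(n_\alpha,t_1)$. The group $G_\alpha$ normalizes $N'$ and centralizes $A'$. So it leaves $\mathbf a'$ fixed and acts on $x_\alpha$ in the usual way. Since $\beta$ is orthogonal to $\alpha$, the function $t^\beta$ depends only on $\mathbf a'$ and is $G_\alpha$-invariant.

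Now $t^{2\rho}=t^\beta p(x_\alpha)$, where $p=t_1^Q$ is a Poisson kernel of $X_\alpha$. Translating by $g\in G_\alpha\cap K$, we see that $t^\beta p(g^{-1}x_\alpha)$ is harmonic on $X$. By the Poisson representation on $X_\alpha$, the function $h$ is an integral of the functions $p(g^{-1}x_\alpha)$ against a bounded density. The lemma follows.
\end{proof}

Let $\xi$ be a linear form on the first layer of $N_\alpha$, viewed as a function on $N_\alpha$, with $\sum_i(X_i\xi)^2=1$. Let $\psi(s)=s^{Q/2}K_{Q/2}(s)$, where $K_{Q/2}$ is the modified Bessel function. It is positive and bounded, decays exponentially, and satisfies $(H^2-QH)\psi=s^2\psi$. So $e^{\mathbf i\lambda\xi(n_\alpha)}\psi(\lambda t_1)$ is bounded and harmonic on $X_\alpha$ for every $\lambda>0$.

Put $\Psi(s)=s^{\beta_1}\psi(s)$. By \eqref{eq:beta}, $\Psi$ decays at least like a power both at $0$ and at $\infty$. We can therefore fix $\Lambda>1$ so large that
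\begin{equation}\label{eq:lacunary}
\sum_{l\in\mathbb Z\setminus\{0\}}2^{|l|}\Psi(\Lambda^l)\leq\tfrac12\Psi(1).
\end{equation}
By Lemma \ref{lem:lift}, the functions
\[
u_l(n,t)=t_2^{\beta_2}\cdots t_r^{\beta_r}\,e^{\mathbf i\Lambda^l\xi(n_\alpha)}\,\Psi(\Lambda^lt_1),\qquad l=1,2,\dots,
\]
are harmonic on $X$. For example, on $SL(3,\R)/SO(3)$ they are constant multiples of $t_2^2\,t_1e^{\mathbf i\Lambda^l(x+\mathbf it_1)}$, where $x=\xi(n_\alpha)$.

If $|c_l|\leq2^l$, the series $\sum c_lu_l$ converges locally uniformly, by the exponential decay of $\Psi$. By elliptic estimates it converges with all derivatives, and its sum is harmonic.

\begin{lem}\label{lem:series}
\begin{enumerate}
\item[(a)] If $(c_l)$ is bounded, then $\sum c_lu_l$ has admissible limit $0$ at every point of $N$.
\item[(b)] If $l_1<l_2<\cdots$, then $v=\sum_i2^iu_{l_i}$ is admissibly bounded at no point of $N$.
\end{enumerate}
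\end{lem}

\begin{proof}
The sum $\sum_l\Psi(\Lambda^ls)$ is bounded in $s$. Hence $\sum_l|u_l|\leq Ct_2^{\beta_2}\cdots t_r^{\beta_r}$, which gives (a). For (b), take $t_1=\Lambda^{-l_i}$. Since $|i'-i|\leq|l_{i'}-l_i|$, inequality \eqref{eq:lacunary} gives
\[
|v(n,t)|\geq2^{i-1}\Psi(1)\,t_2^{\beta_2}\cdots t_r^{\beta_r}\qquad\text{for all }n .
\]
Fix $t_2,\dots,t_r$ below the height of a given admissible region and let $i\to\infty$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:negative} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:negative}]
Suppose that (1) fails. Let $\epsilon=(\epsilon_l)$ be independent uniform signs, and put $u^\epsilon=\sum\epsilon_lu_l$. By Lemma \ref{lem:series}(a), for each $\epsilon$ and almost every $n$ there is a $\nu$ with $\A_\nu u^\epsilon(n)<\infty$. These quantities are jointly measurable in $(n,\epsilon)$. By Fubini's theorem, there are a functional $\A=\A_\nu$, a number $M$ and a set $E_0$ of positive measure such that
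\[
\mathbb P\big(\A u^\epsilon(n)\leq M\big)>0\qquad\text{for }n\in E_0 .
\]

Fix $n\in E_0$. By the martingale convergence theorem, we can prescribe finitely many signs $\epsilon_1,\dots,\epsilon_{l_0}$ so that the conditional probability of this event exceeds $1-1/48$. Let $\Sigma$ be the set of tails $(\epsilon_l)_{l>l_0}$ such that both the tail and its negative complete the prescribed signs to a point of the event. Then $\mathbb P(\Sigma)>1-1/24$. The triangle inequality for $\A$ gives
\begin{equation}\label{eq:tail}
\A\Big(\sum_{l>l_0}\epsilon_lu_l\Big)(n)\leq M\qquad\text{on }\Sigma .
\end{equation}
For square summable complex numbers $z_l$ we have $\mathbb E|\sum\epsilon_lz_l|^4\leq3(\sum|z_l|^2)^2$. By the Paley--Zygmund inequality, $|\sum\epsilon_lz_l|^2\geq\frac12\sum|z_l|^2$ with probability at least $1/12$. Therefore
\[
\int_\Sigma\Big|\sum_{l>l_0}\epsilon_lz_l\Big|^2d\mathbb P\geq\frac1{48}\sum_{l>l_0}|z_l|^2 .
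\]
Apply this with $z_l=D_iu_l(x)$, integrate against $w_i(n,x)\,dx$, and sum over $i$. By \eqref{eq:tail},
\begin{equation}\label{eq:l2}
\sum_{l>l_0}\A u_l(n)^2\leq48M^2 .
\end{equation}

There are only countably many values of $l_0$. So \eqref{eq:l2} holds with one fixed $l_0$ on a set $E$ of finite positive measure. In particular, $\|\A u_l\|_{L^2(E)}\to0$. Choose $l_1<l_2<\cdots$ with $\|\A u_{l_i}\|_{L^2(E)}\leq4^{-i}$, and put $v=\sum2^iu_{l_i}$. By Minkowski's inequality, $\|\A v\|_{L^2(E)}\leq1$. Together with Lemma \ref{lem:series}(b), this gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If all irreducible factors have rank one, harmonic functions are solutions, and by Theorem \ref{thm:product} the functionals \eqref{eq:area} with rational $a,\tau$ give an area theorem. Otherwise Theorem \ref{thm:negative} applies. An admissible limit implies admissible boundedness, so each of its two alternatives rules out an area theorem.
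\end{proof}

\section{Maximum principle and the local Fatou theorem}

Let $\Delta$ be the Laplace--Beltrami operator of $X$. In the flat model, the Poisson integral of $f\in L^\infty(N)$ is
\[
\mathcal Pf(n,t)=\int_Nf(n\delta_tm)\,p(m)\,dm,
\]
where $p$ is positive and has integral one. We use two known theorems. Every bounded solution of $\Delta v=0$ is the Poisson integral of a bounded function (Furstenberg \cite{Fu}). For $f\in L^\infty(N)$, the function $\mathcal Pf$ has admissible limit $f(n)$ at almost every $n$ (Knapp and Williamson \cite{KW}; see also \cite{Sj}).

\begin{proof}[Proof of Proposition \ref{prop:fatou}]
We may assume that $u$ is real. By taking countable unions and multiplying $u$ by constants, it suffices to fix $U$ and $\tau$ and to consider the closed set $E$ of all $n$ such that $|u|\leq1$ on the region \eqref{eq:region}. Let $\mathcal R$ be the union of these regions over $n\in E$. It is open.

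If $(n,t)\notin\mathcal R$ and all $t_j<\tau$, then $n\delta_t(U^{-1})$ does not meet $E$. In this case
\[
\mathcal P\mathbf 1_{N\setminus E}(n,t)\geq c_0:=\int_{U^{-1}}p\,dm>0 .
\]
So the nonnegative continuous function
\[
\omega=\frac3{c_0}\,\mathcal P\mathbf 1_{N\setminus E}+\frac3\tau\sum_{j=1}^rt_j
\]
is at least $3$ outside $\mathcal R$. It satisfies $\Delta\omega\leq0$, because
\[
\Delta t_j=\big(|\alpha_j|^2-2\langle\rho,\alpha_j\rangle\big)t_j=(1-m_{\alpha_j}-2m_{2\alpha_j})|\alpha_j|^2\,t_j\leq0 .
\]

Define
\[
s_-=\max(u-\omega,-1),\qquad s_+=\min(u+\omega,1)\qquad\text{on }\mathcal R,
\]
and put $s_\pm=\pm1$ outside $\mathcal R$. Near a point outside $\mathcal R$ we have $\omega>2$, so $s_\pm=\pm1$ there. Thus $s_-$ is subharmonic and $s_+$ is superharmonic for $\Delta$ on all of $X$, and $-1\leq s_-\leq s_+\leq1$.

Solve the Dirichlet problem with boundary values $s_-$ on an increasing sequence of balls. By the maximum principle, the solutions increase and stay between $s_-$ and $s_+$. Their limit $v$ is a bounded solution of $\Delta v=0$, and
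\[
|u-v|\leq\omega\qquad\text{on }\mathcal R .
\]
By the two theorems quoted above, at almost every $n\in E$ the function $v$ has an admissible limit and $\omega$ has admissible limit $0$. Every point with $\omega<3$ belongs to $\mathcal R$. Hence $u$ has the same admissible limit as $v$ at $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} A. Boggess and J. C. Polking, Holomorphic extension of CR functions, Duke Math. J. 49 (1982), 757--784.

\bibitem{Br} J. Brossard, Comportement des fonctions biharmoniques l\`a o\`u l'int\'egrale d'aire est finie, Bull. Sci. Math. (2) 103 (1979), 77--95.

\bibitem{Ca1} A. P. Calder\'on, On the behaviour of harmonic functions at the boundary, Trans. Amer. Math. Soc. 68 (1950), 47--54.

\bibitem{Ca2} A. P. Calder\'on, On a theorem of Marcinkiewicz and Zygmund, Trans. Amer. Math. Soc. 68 (1950), 55--61.

\bibitem{Cal} M. Calzi, A note on Hardy spaces on polyhedral tube domains, arXiv:2610.09732.

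\bibitem{CF} S.-Y. A. Chang and R. Fefferman, A continuous version of duality of $H^1$ with BMO on the bidisc, Ann. of Math. 112 (1980), 179--201.

\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.

\bibitem{FGWW} Z. Fu, L. Grafakos, W. Wang and Q. Wu, Characterizations of Hardy spaces on tube domains over polyhedral cones, arXiv:2603.16097.

\bibitem{Fu} H. Furstenberg, A Poisson formula for semi-simple Lie groups, Ann. of Math. 77 (1963), 335--386.

\bibitem{GS} R. F. Gundy and E. M. Stein, $H^p$ theory for the poly-disc, Proc. Nat. Acad. Sci. U.S.A. 76 (1979), 1026--1029.

\bibitem{He} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem{Ho} L. H\"ormander, Hypoelliptic second order differential equations, Acta Math. 119 (1967), 147--171.

\bibitem{KW} A. W. Knapp and R. E. Williamson, Poisson integrals and semisimple groups, J. Analyse Math. 24 (1971), 53--76.

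\bibitem{KP1} A. Kor\'anyi and R. B. Putz, Local Fatou theorem and area theorem for symmetric spaces of rank one, Trans. Amer. Math. Soc. 224 (1976), 157--168.

\bibitem{KP2} A. Kor\'anyi and R. B. Putz, An area theorem for products of symmetric spaces of rank one, Bull. Sci. Math. (2) 105 (1981), 3--16.

\bibitem{LPW} J. Li, J. Pipher and L. Wu, Chernoff--Hoeffding inequalities, almost orthogonality and bounded multi-parameter square functions, arXiv:2611.39239.

\bibitem{MM} M.-P. Malliavin and P. Malliavin, Int\'egrales de Lusin--Calder\'on pour les fonctions biharmoniques, Bull. Sci. Math. (2) 101 (1977), 357--384.

\bibitem{Me} K. G. Merryfield, On the area integral, Carleson measures and $H^p$ in the polydisc, Indiana Univ. Math. J. 34 (1985), 663--685.

\bibitem{Sj} P. Sj\"ogren, Admissible convergence of Poisson integrals in symmetric spaces, Ann. of Math. 124 (1986), 313--335.

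\bibitem{St61} E. M. Stein, On the theory of harmonic functions of several variables II. Behavior near the boundary, Acta Math. 106 (1961), 137--174.

\bibitem{St70} E. M. Stein, Some problems in harmonic analysis suggested by symmetric spaces and semi-simple groups, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 1, 173--189.

\bibitem{WW} W. Wang and Q. Wu, Decomposition theorems for Hardy spaces on products of Siegel upper half spaces and bi-parameter Hardy spaces, arXiv preprint, February 2023.

\end{thebibliography}

\end{document}
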